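\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\RP}{\mathbb{RP}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Cfill}{\widehat{C}}

\title[The Least Number of Real Nodal Curves]{The Least Number of Real Nodal
 Curves through Points in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotics of the least number of real plane curves of degree
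$d$ with $\delta$ nodes through $d(d+3)/2-\delta$ general real points. For fixed
$\delta$, the least proportion of real curves among the complex solutions tends
to $6^{-\delta}$. If a proportion $\theta>0$ of the points is real and the others
form conjugate pairs, it tends to $(\theta/6)^\delta$. Welschinger's signed count
is not invariant in positive genus, and our lower bound comes instead from an
exterior power of a twisted cohomology group. A toric degeneration shows that the
bound is asymptotically sharp.
\end{abstract}

\maketitle

\section*{Introduction}

Some geometric problems have many real solutions for every choice of real data.
One would like to know which problems behave in this way, why they do, and how
few real solutions they can have.

The usual explanation is a topological degree. This is how Eremenko and
Gabrielov~\cite{EG} obtained lower bounds in the Schubert calculus, and how
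Soprunova and Sottile~\cite{SS} obtained them for sparse polynomial systems. One
motivation for the latter work was the count of rational plane curves through real
points. There Welschinger~\cite{We} found an invariant signed count, which
Itenberg, Kharlamov, and Shustin~\cite{IKS03,IKS04} showed to be large, using the
tropical methods of Mikhalkin~\cite{Mi}.

This explanation breaks down in positive genus. In every degree $d\geq4$,
Welschinger's signed count depends on the points, both for elliptic curves and for
curves with one node, and the problem of counting real plane curves of positive
genus was left open in~\cite{IKS03}. Tropical methods apply in every genus, but
only to special configurations. Invariant counts in positive genus are known for
certain del Pezzo surfaces with disconnected real part~\cite{Sh15} and for
threefolds~\cite{NZ}. For plane curves with one node, the Euler characteristic
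computation of Degtyarev and Kharlamov~\cite{DK} gives a lower bound
(see~\cite[\S4]{IKS03}). For plane curves of positive genus with two or more
nodes, we know of no published lower bound that holds for all general real
configurations, other than parity.
\smallskip

We solve this problem asymptotically for any fixed number $\delta$ of nodes. There
are about $(3d^2)^\delta/\delta!$ complex curves of degree $d$ with $\delta$ nodes
through $n=d(d+3)/2-\delta$ general points. We show that when the points are real,
the least possible number of real curves among them is
\[
   \bigl(1+o(1)\bigr)\,\frac{1}{\delta!}\Bigl(\frac{d^2}{2}\Bigr)^{\delta}\,.
\]
Thus a positive proportion of the solutions is always real, and the best constant
is $6^{-\delta}$. The lower bound is explicit. For instance, at least 43 of the
225 elliptic quartics through 12 general real points are real. It keeps the same
asymptotic form when $\delta$ grows like a small multiple of $\log d$. We obtain
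no bound for curves of fixed genus and large degree.

In place of a degree we use the dimension of a vector space. Blowing up the real
points gives a surface $M$ of very negative Euler characteristic. Its first
cohomology $H$, with coefficients in a generic local system of rank one, has
dimension $-\chi(M)$. Once contractible ovals are discarded, a smooth real curve
has no cohomology with these coefficients, and each real crossing contributes at
most one dimension. We show that no nonzero element of $\bigwedge^\delta H$
vanishes on every curve of a linear system of dimension $\delta$. This forces
$\binom{-\chi(M)}{\delta}$ curves with $\delta$ crossings.

Several earlier ideas lie behind this argument. Gromov~\cite{Gr} showed that the
topology of a manifold, measured by its simplicial volume, forces multiple points
in the discriminant of a generic map. Kool, Shende, and Thomas~\cite{KST} count
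nodal curves using finite sets of points on the curves of a linear system, and
G\"ottsche and Shende~\cite{GS} give a signed real version. Exterior powers arise
here as they do in Macdonald's work on symmetric products~\cite{Ma}, and generic
local systems play the role that they have in Morse--Novikov theory.
\smallskip

Section~\ref{S:problem} contains the statements. In Section~\ref{S:surface} we
prove an inequality for linear families of curves on a closed surface, and in
Section~\ref{S:bound} we deduce the lower bound from it. The last two sections
construct configurations with few real solutions. Section~\ref{S:pencils} supplies
pencils with few real singular members, and Section~\ref{S:sharp} assembles them by
a toric degeneration in the manner of Viro~\cite{Vi} and Shustin~\cite{Sh98}.

\section{Nodal Curves through Real Configurations}\label{S:problem}

Fix integers with $1\leq\delta\leq d-2$, and set
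\[
   n\ :=\ \frac{d(d+3)}{2}-\delta\qquad\text{and}\qquad D\ :=\ 3(d-1)^2\,.
\]
A plane curve is {\it $\delta$-nodal} if it has exactly $\delta$ singular points
and each is a node. Such a curve of degree $d$ is irreducible, as $\delta<d-1$, and
its genus is $\binom{d-1}{2}-\delta$. The number of these curves through $n$
general points of the complex plane $\P^2$ is the {\it Severi degree}
$N^{d,\delta}$. For fixed $\delta$ and large $d$ it is a polynomial in $d$ with
leading term $(3d^2)^\delta/\delta!$~\cite{DI,FM}.

\begin{defn}
A {\it real configuration of type $r$} is a set $P\subset\P^2$ of $n$ points which
is stable under conjugation and has exactly $r$ real points. Let $R(P)$ be the
number of real $\delta$-nodal curves of degree $d$ containing $P$. Let $R^+(P)$ be
the number of those whose nodes are all crossings of two real branches.
\end{defn}

We call $P$ {\it general} if it lies in a fixed nonempty Zariski open subset of
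$(\P^2)^n$. We take this subset small enough that $P$ imposes independent
conditions on curves of degree $d$ and Lemma~\ref{L:general} below holds. General
configurations are dense among the real configurations of each type. For
$r\equiv n\bmod 2$, let $R_{\min}(d,\delta,r)$ be the minimum of $R(P)$ over all
general real configurations of type $r$.

\begin{thm}\label{T:main}
Fix $\delta\geq1$ and $\theta>0$. As $d\to\infty$, uniformly for
$\theta n\leq r\leq n$ with $r\equiv n\bmod2$,
\[
   \frac{r^\delta}{\delta!}-O\bigl(d^{2\delta-2}\bigr)\ \leq\
   R_{\min}(d,\delta,r)\ \leq\
   \frac{r^\delta}{\delta!}+O\bigl(d^{2\delta-1/3}\bigr)\,.
\]
In particular, when all of the points are real,
\[
   \lim_{d\to\infty}\frac{R_{\min}(d,\delta,n)}{N^{d,\delta}}\ =\ \frac{1}{6^\delta}\,.
\]
\end{thm}

The first inequality comes from a bound which holds in every degree.

\begin{thm}\label{T:explicit}
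Let $\epsilon\in\{0,1\}$ be the parity of $d$. For every general real configuration
$P$ of type $r\geq1$,
\[
   R^+(P)\ \geq\ \binom{r-1+\epsilon}{\delta}\ -\
   \sum_{(t,j)}\binom{r}{t}\frac{D^{\delta-2t-j}}{(\delta-2t-j)!}\,,
\]
where the sum is over the pairs $(t,j)\neq(0,0)$ with $t\geq0$,
$0\leq j\leq\epsilon$, and $2t+j\leq\delta$.
\end{thm}

Indeed, the first term is $r^\delta/\delta!+O(d^{2\delta-2})$, and the term indexed
by $(t,j)$ is $O(d^{2(\delta-t-j)})$. We prove Theorem~\ref{T:explicit} in
Section~\ref{S:bound} and the second inequality of Theorem~\ref{T:main} in
Section~\ref{S:sharp}.

\begin{ex}\label{Ex:two}
Let $\delta=2$ and $r=n$. The bound is $\binom{n-1}{2}-n$ for even $d$ and
$\binom{n}{2}-n-D$ for odd $d$, while
$N^{d,2}=\frac32(d-1)(d-2)(3d^2-3d-11)$.
\begin{center}\medskip
\begin{tabular}{|c||c|c|c|c|c|}\hline
 $d$        & 4   & 5   & 6     & 10     & 100\\\hline
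 $n$        & 12  & 18  & 25    & 63     & 5,148\\\hline
 lower bound& 43  & 87  & 251   & 1,828  & 13,238,083\\\hline
 $N^{d,2}$  & 225 & 882 & 2,370 & 27,972 & 432,064,017\\\hline
\end{tabular}\medskip
\end{center}
The ratio of the last two rows tends to $1/36$.
\end{ex}

The number of nodes may also grow with the degree.

\begin{cor}\label{C:uniform}
If $P$ consists of $n$ general real points, then
\[
   R^+(P)\ \geq\ \Bigl(1-\frac{6^\delta\delta^2}{n}\Bigr)\frac{n^\delta}{\delta!}\,.
\]
This is $(1-o(1))\,n^\delta/\delta!$ whenever $\delta\leq c\log_6 d$ with $c<2$ fixed.
\end{cor}

\begin{proof}
We may assume that $x:=\delta^2/n\leq1$. The first term in
Theorem~\ref{T:explicit} is at least
$(n-\delta)^\delta/\delta!\geq(1-x)n^\delta/\delta!$. Since $D\leq6n$, the term
indexed by $(t,j)$ is at most
\[
   \frac{(6n)^\delta}{\delta!}\cdot\frac{(x/36)^t}{t!}\,(x/6)^j\,.
\]
The sum is therefore at most $(6n)^\delta/\delta!$ times $e^{7x/36}-1\leq x/4$.
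Finally, $1+6^\delta/4\leq6^\delta$.
\end{proof}

\section{Linear Families of Curves on a Surface}\label{S:surface}

Let $M$ be a closed connected surface with $\chi(M)<0$, not necessarily orientable.
Its universal cover is a plane and its fundamental group is torsion-free. Every
contractible simple closed curve in $M$ bounds a disc~\cite{Ep}. A path-connected
subset of $M$ is {\it essential} if it contains a loop which is not contractible
in $M$.

Let $\xi$ be a real line bundle on $M$, let $W$ be a vector space of continuous
sections of $\xi$ of dimension $\delta+1$, and set
$\Lambda:=\P(W)\simeq\RP^\delta$. For $b=[F]\in\Lambda$, let $C_b$ be the zero set
of $F$. We assume that each $C_b$ is a finite graph, that is, a subcomplex of
dimension at most one in some triangulation of $M$.

\begin{defn}
Let $C_b^\ess$ be the union of the essential components of $C_b$. The {\it rank} of
$b$ is $\rho(b):=-\chi(C_b^\ess)$.
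\end{defn}

The rank is nonnegative. A smooth curve has rank zero, and the rank of a curve with
only transverse double points is the number of them on essential components.

\begin{thm}\label{T:surface}
Suppose that every essential component of every $C_b$ contains a loop of infinite
order in $H_1(M;\Z)$. Then
\[
   \sum_{b\in\Lambda}\binom{\rho(b)}{\delta}\ \geq\ \binom{-\chi(M)}{\delta}\,.
\]
\end{thm}

We allow the sum to be infinite, and we make no genericity assumption on $W$.

\begin{ex}
Let $M$ be the blowup of $\RP^2$ at four general points and let $\Lambda$ be the
pencil of conics through them. Then $\chi(M)=-3$. The three pairs of lines have
rank 1 and the other conics have rank 0, so equality holds.
\end{ex}

The proof of Theorem~\ref{T:surface} takes three lemmas. The first removes the
inessential components from the family. Define the {\it filled curve} $\Cfill_b$ to
be the union of $C_b^\ess$ and the inessential components of $M-C_b^\ess$.

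\begin{lemma}\label{L:fill}
Each component of $\Cfill_b-C_b^\ess$ is an open disc. The set
\[
   G\ :=\ \{(b,x)\in\Lambda\times M\mid x\notin\Cfill_b\}
\]
is open, and the line bundle $\calO(1)\boxtimes\xi$ is trivial on $G$.
\end{lemma}

\begin{proof}
A disc contains no essential set. Hence a closed disc whose boundary misses
$C_b^\ess$ is disjoint from $C_b^\ess$. If $U$ is an inessential component of
$M-C_b^\ess$, then every simple closed curve in $U$ therefore bounds a disc in $U$.
Thus $U$ is simply connected, and so it is an open disc.

Call a closed disc $\Delta\subset M$ {\it admissible} for $b$ if $\partial\Delta$
lies in an essential component of $M-C_b$. We claim that $M-\Cfill_b$ is the union
of the interiors of the admissible discs. An admissible disc misses $C_b^\ess$, and
the component of $M-C_b^\ess$ containing it is essential. This gives one inclusion.

For the other, let $x$ lie in an essential component $U$ of $M-C_b^\ess$. The set
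$(C_b\cap U)\cup\{x\}$ is a finite graph with inessential components. Choose
disjoint regular neighborhoods of these components in $U$. Each boundary circle of
such a neighborhood $N$ bounds a disc, which lies in $U$. One of these discs
contains $N$. Otherwise $M$ would be obtained by attaching discs to $N$, and the
trivial map $\pi_1(N)\to\pi_1(M)$ would be surjective. Choose one such disc for
each $N$. These discs have disjoint boundaries, so any two are nested or disjoint.
Removing the maximal ones from $U$ leaves a connected subset of $M-C_b$ into which
every loop of $U$ can be pushed. Thus the maximal discs are admissible, and one of
them has $x$ in its interior. This proves the claim.

If $\Delta$ is admissible for $[F]$, then $F$ has no zero on some compact connected
essential set containing $\partial\Delta$. Hence $\Delta$ remains admissible when
$F$ is perturbed, and so $G$ is open.

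Let $([F],x)\in G$ and choose an admissible disc $\Delta$ with $x$ in its interior.
Orient $\xi$ over $\Delta$ so that $F$ is positive on $\partial\Delta$. We check
that a second choice $\Delta'$ gives the same orientation of the fiber $\xi_x$.
Trivialize $\xi$ on the universal cover, so that $F$ becomes a function there, and
lift $\Delta$ and $\Delta'$ to discs containing the same lift of $x$. Let $\Omega$
and $\Omega'$ be the components of $\{F\neq0\}$ which contain their boundaries.
Each is stable under an infinite group of deck transformations, and so neither lies
in a compact set. If the two boundaries meet, then $\Omega=\Omega'$. If they do
not, then one lifted disc lies inside the other. The component containing the inner
boundary must then cross the outer boundary, and again $\Omega=\Omega'$. Thus $F$
has the same sign on both boundaries.

The resulting orientation of $\xi_x$ is locally constant in $(F,x)$, and it is
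reversed when $F$ is multiplied by a negative number. It is therefore an
orientation of $\calO(1)\boxtimes\xi$ over $G$.
\end{proof}

Let $\K$ be the field of fractions of the group ring of
$H_1(M;\Z)/\text{torsion}$ over $\Z/2$. Let $\calL$ be the tautological local
system of rank one over $\K$. Its holonomy along a loop is nontrivial exactly when
that loop has infinite order in $H_1(M;\Z)$. As $\K$ has characteristic 2,
Poincar\'e duality holds without orientations. Since $\calL$ is nontrivial,
$H^0(M;\calL)$ and $H^2(M;\calL)$ vanish, and so
\[
   H\ :=\ H^1(M;\calL)\qquad\text{has dimension}\qquad -\chi(M)\,.
\]
We use sheaf cohomology, referring to~\cite{Br} for its standard properties.

\begin{lemma}\label{L:fiber}
Under the hypothesis of Theorem~$\ref{T:surface}$, we have $H^0(\Cfill_b;\calL)=0$
and $\dim H^1(\Cfill_b;\calL)\leq\rho(b)$.
\end{lemma}

\begin{proof}
The holonomy of $\calL$ is nontrivial on each component of $C_b^\ess$, and each
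component of $\Cfill_b$ contains one of these. Thus $H^0$ vanishes for both spaces.
It follows that $H^1(C_b^\ess;\calL)$ has dimension $\rho(b)$. The restriction
$H^1(\Cfill_b;\calL)\to H^1(C_b^\ess;\calL)$ is injective, as an open disc has no
compactly supported cohomology in degree one.
\end{proof}

\begin{lemma}\label{L:inject}
Under the hypothesis of Theorem~$\ref{T:surface}$, restriction gives an injection
\[
   H^{\otimes\delta}\ \longrightarrow\
   \prod_{b\in\Lambda}H^1(\Cfill_b;\calL)^{\otimes\delta}\,.
\]
\end{lemma}

\begin{proof}
By the K\"unneth formula,
$H^{\otimes\delta}=H^\delta(M^\delta;\calL^{\boxtimes\delta})$. Let $\alpha$ be a
nonzero element. By Poincar\'e duality there is a class $\beta$, with coefficients
in the dual local system, such that $\alpha\beta\neq0$ in
$H^{2\delta}(M^\delta;\K)$. We use the same letters for the pullbacks of these
classes to $\Lambda\times M^\delta$. Set
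\[
   Z\ :=\ \{(b,x_1,\dotsc,x_\delta)\in\Lambda\times M^\delta\mid
            x_1,\dotsc,x_\delta\in\Cfill_b\}\,.
\]
By Lemma~\ref{L:fill}, $Z$ is compact, and its complement is the union of the open
sets $G_i$ defined by $x_i\notin\Cfill_b$.

We first show that $\alpha|_Z\neq0$. Let $w$ generate $H^1(\Lambda;\Z/2)$, and let
$w_i$ be the first Stiefel--Whitney class of $\xi$ on the $i$th factor of
$M^\delta$. By Lemma~\ref{L:fill}, $w+w_i$ vanishes on $G_i$. If $\alpha$ vanished
on $Z$, it would vanish on an open neighborhood of $Z$. That neighborhood and
$G_1,\dotsc,G_\delta$ cover $\Lambda\times M^\delta$, so the cup product
$\alpha\prod_i(w+w_i)$ would be zero. But $\alpha\beta$ has top degree on
$M^\delta$, and therefore
\[
   \alpha\beta\prod_{i=1}^\delta(w+w_i)\ =\ \alpha\beta\,w^\delta\ \neq\ 0\,.
\]

Now consider the projection $\pi\colon Z\to\Lambda$. It is proper, so the stalk of
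$R^i\pi_*\calL^{\boxtimes\delta}$ at $b$ is the $i$th cohomology of the fiber
$(\Cfill_b)^\delta$. By Lemma~\ref{L:fiber} and the K\"unneth formula, this is zero
for $i<\delta$, and it is $H^1(\Cfill_b;\calL)^{\otimes\delta}$ for $i=\delta$. The
Leray spectral sequence gives
\[
   H^\delta(Z;\calL^{\boxtimes\delta})\ =\
   H^0(\Lambda;R^\delta\pi_*\calL^{\boxtimes\delta})\,.
\]
Thus $\alpha|_Z$ is a nonzero section of a sheaf, and so it is nonzero in some stalk.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:surface}$]
For a vector space $V$ over any field, antisymmetrization
\[
   v_1\wedge\dotsb\wedge v_\delta\ \longmapsto\
   \sum_{\sigma\in S_\delta}\operatorname{sign}(\sigma)\,
   v_{\sigma(1)}\otimes\dotsb\otimes v_{\sigma(\delta)}
\]
is an injection $\bigwedge^\delta V\to V^{\otimes\delta}$ which commutes with
linear maps. Hence Lemma~\ref{L:inject} implies that
\[
   \textstyle\bigwedge^\delta H\ \longrightarrow\
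   \prod_{b\in\Lambda}\bigwedge^\delta H^1(\Cfill_b;\calL)
\]
is injective. Compare dimensions using Lemma~\ref{L:fiber}.
\end{proof}

\section{Computation of the lower bound}\label{S:bound}

We apply Theorem~\ref{T:surface} to a blowup of $\RP^2$. This requires two lemmas
on complex curves and two on real curves. The {\it cogenus} $k(C)$ of a reduced
plane curve is the sum of the delta invariants of its singular points. The delta
invariant of a singular point is positive, it is at least the number of branches
minus one, and it equals 1 for a node.

\begin{lemma}\label{L:general}
For general $P$, every curve $C$ of degree $d$ containing $P$ is reduced, and the
following holds for all $q$ in a nonempty Zariski open subset of\/ $\P^2$. If $C$ is
singular at $t$ points of $P$ and has multiplicity at least $j\in\{0,1,2\}$ at $q$,
then
\[
   k(C)+t+j\ \leq\ \delta\,.
\]
Equality holds for only finitely many curves, and their singularities are nodes.
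\end{lemma}

\begin{proof}
The curves of degree $d$ form a projective space of dimension $n+\delta$. Those
containing a doubled curve of degree $a$, where $1\leq a\leq d/2$, have codimension
$a(4d-5a+3)/2>\delta$. None of them contains $n$ general points.

The reduced curves of cogenus $k$ form a family of dimension at most $n+\delta-k$,
and those having a singularity other than a node form a family of dimension less
than $n+\delta-k$~\cite[Props.~2.1 and~2.2]{CH}. Consider the tuples
$(C,p_1,\dotsc,p_n,q)$ in which $C$ has cogenus $k$, contains every $p_i$, is
singular at $t$ specified points $p_i$, and has multiplicity at least $j$ at $q$.
They form a family of dimension at most
\[
   (n+\delta-k)+(n-t)+(2-j)\ =\ (2n+2)+(\delta-k-t-j)\,.
\]
The general fiber of its projection to $(\P^2)^{n+1}$ is empty if $k+t+j>\delta$.
If $k+t+j=\delta$, that fiber is finite and involves only nodal curves.
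\end{proof}

Fix $P$ and $q$ as in Lemma~\ref{L:general}.

\begin{lemma}\label{L:bezout}
Let $S\subset P$ have $t$ elements, let $j\in\{0,1\}$, and set $m:=\delta-2t-j$.
Consider the curves of degree $d$ and cogenus $\delta-t-j$ which contain $P$, are
singular along $S$, and contain $q$ if $j=1$. There are none if $m<0$, and otherwise
there are at most $D^m/m!$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:general} these curves are finite in number, and each has exactly $m$
nodes outside $S$. The conditions at $P$, $S$, and $q$ define a linear system
$\P^{m'}$ with $m'\geq m$. Each of our curves gives $m!$ solutions to the $3m$
equations
\[
   \nabla F(x_1)\ =\ \dotsb\ =\ \nabla F(x_m)\ =\ 0
   \qquad\text{on}\qquad\P^{m'}\times(\P^2)^m\,.
\]
These solutions are isolated, since the curve in any nearby solution has at least
$m+t$ singular points and so is again one of our curves. If there is such a
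solution, then $m'=m$ for reasons of dimension. By the multihomogeneous B\'ezout
theorem~\cite{MS}, the number of isolated solutions is at most the coefficient of
$h^mh_1^2\dotsb h_m^2$ in $\prod_{i=1}^m(h+(d-1)h_i)^3$. This coefficient is $D^m$.
\end{proof}

Now let $P$ be a general real configuration of type $r$, and choose $q$ to be real
and not in $P$. Let $X$ be the set of real points of $P$, together with $q$ if $d$
is odd. Let $M$ be the blowup of $\RP^2$ along $X$, with exceptional circles $E_x$.
Then
\[
   -\chi(M)\ =\ r-1+\epsilon\,.
\]
We may assume that this is positive, as otherwise Theorem~\ref{T:explicit} is
trivial.

Let $W$ be the space of real forms of degree $d$ vanishing on $P$. It has dimension
$\delta+1$. We view it as a space of sections of the line bundle $\xi$ of the
divisor $dL-\sum_pE_p$, where $L$ is a line and $p$ runs over the real points of
$P$. Let $b\in\Lambda$ correspond to the plane curve $C$. Then $C_b$ is the union
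of the real locus of the strict transform of $C$, the circles $E_p$ for which $C$ is
singular at $p$, and the circle $E_q$ if $q\in X\cap C$. It is a real algebraic
curve, and so it is a finite graph whose vertices have even valence.

\begin{lemma}\label{L:loops}
Every essential component $\Gamma$ of $C_b$ contains a loop of infinite order in
$H_1(M;\Z)$.
\end{lemma}

\begin{proof}
The surface $M$ is a connected sum of projective planes. With suitable
orientations, $H_1(M;\Z)$ is generated by $L$ and the $E_x$, subject only to
$2\upsilon=0$, where $\upsilon:=L+\sum_xE_x$. Thus the $E_x$ are linearly
independent, and $\upsilon$ is the only nonzero torsion class. Modulo 2, the classes
$L$ and $E_x$ are an orthonormal basis for the intersection form. The lemma is clear
if $\Gamma$ contains some $E_x$, so suppose that it contains none.

Suppose first that $\Gamma$ meets no $E_x$, so that $\Gamma\subset\RP^2-X$. It
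contains a simple closed curve which is not contractible in $M$. If this curve is
one-sided, its class modulo 2 is $L$, which is neither $0$ nor $\upsilon$. Otherwise
it bounds a disc in $\RP^2$. That disc contains a nonempty subset $Y$ of $X$, and
the curve has class $\sum_{x\in Y}\pm2E_x$. In both cases it has infinite order.

Suppose next that $\Gamma$ meets some $E_p$. Then $p\in P$ is a smooth point of $C$,
and $\Gamma$ crosses $E_p$ once, transversally. The sum $[\Gamma]$ of the edges of
$\Gamma$ is therefore a nonzero class in $H_1(M;\Z/2)$. As it is a sum of classes of
loops in $\Gamma$, it suffices to show that $[\Gamma]\neq\upsilon$. If $d$ is odd,
this holds because $\Gamma$ misses $E_q$. Let $d$ be even and suppose that
$[\Gamma]=\upsilon$. Then $\Gamma$ meets every $E_x$, so $C$ is smooth along $X$ and
$C_b$ maps homeomorphically onto $C(\R)$. The image of $\Gamma$ is nonzero in
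$H_1(\RP^2;\Z/2)$. The class of $C(\R)$ is zero, as $C$ is reduced of even degree,
so some other component of $C(\R)$ is also nonzero. This is impossible, since any
two nonzero cycles in $\RP^2$ meet.
\end{proof}

\begin{lemma}\label{L:rank}
Let $t$ be the number of real points of $P$ at which $C$ is singular. Set $j=1$ if
$q\in X\cap C$, and $j=0$ otherwise. Then $\rho(b)\leq k(C)+t+j$. If $C$ is nodal,
$t=j=0$, and equality holds, then every node of $C$ is a crossing of two real
branches.
\end{lemma}

\begin{proof}
Take the disjoint union of the real locus of the normalization of $C$ and the $t+j$
exceptional circles contained in $C_b$. This is a union of circles. Its map to $C_b$
is injective outside a finite set and misses only isolated points. The preimage of
$C_b^\ess$ is a union of some of these circles. Thus $\rho(b)$ is the sum over
$z\in C_b^\ess$ of the number of preimages of $z$, minus one.

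Group the points $z$ by their image $x\in\RP^2$, and let $\beta_x$ be the number of
real branches of $C$ at $x$. If $x\in X$ and $E_x\subset C_b$, this group
contributes at most $\beta_x$. Otherwise it contributes at most
$\max(\beta_x-1,0)$. The last number is at most the delta invariant of $C$ at $x$,
and for a node they are equal only if $\beta_x=2$. Nonreal singular points
contribute nothing. Both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:explicit}$]
By Lemmas~\ref{L:general} and~\ref{L:rank}, we have $\rho(b)\leq\delta$ for all
$b$. By Lemma~\ref{L:loops} we may apply Theorem~\ref{T:surface}, and so at least
$\binom{r-1+\epsilon}{\delta}$ real curves through $P$ have rank $\delta$. Each of
them has $k(C)+t+j=\delta$ and is nodal. By Lemma~\ref{L:rank}, those with $t=j=0$
are counted by $R^+(P)$. By Lemma~\ref{L:bezout}, the number with any other given
$(t,j)$ is at most the corresponding term of the sum.
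\end{proof}

\begin{ex}
For the quartics of Example~\ref{Ex:two}, the surface $M$ has Euler characteristic
$-11$, and so at least $\binom{11}{2}=55$ curves have rank 2. Each of the 12 points
is a singular point of exactly one quartic in the net. That quartic has a single
node, but its two branches may both cross the exceptional circle. Discarding these
12 curves leaves 43.
\end{ex}

\section{Pencils with few real singular members}\label{S:pencils}

Let $e$ be a large even integer. Let $V_e$ be the space of polynomials in $x$ and
$y$ of degree at most $e$ in each variable. They define curves of bidegree $(e,e)$
in $\P^1\times\P^1$. Set
\[
   \mu\ :=\ (e+1)^2-2\qquad\text{and}\qquad \nu\ :=\ 2e^2+(2e-2)^2\,.
\]
A pencil in $V_e$ is determined by $\mu$ general points, and $\mu$ is odd. The
constant 6 in Theorem~\ref{T:main} appears here as the limit of $\nu/\mu$.

\begin{lemma}\label{L:pencil}
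For each odd $s$ with $1\leq s\leq\mu$ there is a two-dimensional subspace
$U\subset V_e$, defined over $\R$, with the following properties.
\begin{enumerate}
\item[(i)] $U$ is the space of all polynomials in $V_e$ which vanish on a certain
 set of $\mu$ points of $(\C^\times)^2$. This set is stable under conjugation and
 has exactly $s$ real points.
\item[(ii)] There is a set $N\subset(\C^\times)^2$ of $\nu$ points, each of which is
 a node of a member of $U$ and is not a base point of $U$. At most $s+O(e^{3/2})$ of
 them are real, uniformly in $s$.
\item[(iii)] The coefficients of $1$ and $x^e$ are coordinates on $U$, and so are
 the coefficients of $y^e$ and $x^ey^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $m:=2\lceil\sqrt{e+1}\,\rceil$ and $a:=\max(m+2,\,2\lfloor\sqrt{s}/2\rfloor)$.
These are even, $a\leq e$, and
\begin{equation}\label{E:am}
   s\ \leq\ (a+2)^2\ \leq\ a^2+m^2\ \leq\ s+O(e)\,.
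\end{equation}

We first find a real rational function $f$ of degree $e$ with $a$ real zeros, $m$
real poles, and at most $a+m$ real critical points. Writing $x=\tan\vartheta$, let
$f_0(x):=\cos((a-m)\vartheta)$. This is a rational function of degree $a-m$. On
$\RP^1$ it has $a-m$ simple zeros, $a-m$ simple critical points, and no poles.
Choose distinct complex numbers $z_1,\dotsc,z_{e-a+m}$ which avoid the zeros, poles,
and critical points of $f_0$, with $m$ of them real and the rest in conjugate pairs.
For a small real $\eta\neq0$, set
\[
   f(x)\ :=\ f_0(x)\prod_i\frac{x-z_i-\eta}{x-z_i}\,.
\]
This has the required degree, zeros, and poles. As $\eta\to0$ it converges to $f_0$
away from the $z_i$. Near each $z_i$ the function $f'/f$ has two poles, and so it has
two zeros by the argument principle. Thus $f$ has $(a-m)+2m$ critical points,
counted with multiplicity, in a neighborhood of $\RP^1$. After a small real
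perturbation, $f$ has $e$ zeros, $e$ poles, and $2e-2$ critical points, all distinct
and all in $\C^\times$.

Write $f=g/h$ and consider the pencil spanned by $g(x)h(y)$ and $h(x)g(y)$. Its
$2e^2$ base points are the pairs of two zeros and the pairs of two poles of $f$.
They are simple, and $a^2+m^2$ of them are real. The map $f(x)/f(y)$ to $\P^1$ has a
nondegenerate critical point at each pair consisting of a zero and a pole, in either
order, and at each pair of critical points of $f$. These $\nu$ points are nodes of
members of the pencil. By~\eqref{E:am}, the number which are real is at most
\[
   2am+(a+m)^2\ \leq\ s+O(e^{3/2})\,.
\]

Simple base points and nondegenerate critical points persist under a small real
perturbation of the pencil, and they remain real or nonreal. Let $U$ be a general
such perturbation. Then (ii) and (iii) hold. A general curve of bidegree $(e,e)$ is
irreducible, and $V_e$ embeds it as a nondegenerate curve in $\P^\mu$. By the general
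position theorem~\cite[Ch.~III, \S1]{ACGH}, any $\mu$ points of a general hyperplane
section of such a curve are linearly independent. Thus any $\mu$ base points of $U$
impose independent conditions on $V_e$, and so they cut out $U$. By~\eqref{E:am},
$U$ has at least $s$ real base points and, as $e$ is large, at least $\mu-s$ nonreal
ones. Since $\mu-s$ is even, this gives~(i).
\end{proof}

\section{Sharpness from toric degeneration}\label{S:sharp}

We now prove the second inequality of Theorem~\ref{T:main}. We tile most of the
Newton triangle by squares and place a pencil from Lemma~\ref{L:pencil} on each
square. Almost all $\delta$-nodal curves through the resulting configuration arise
by choosing a node in each of $\delta$ squares, and such a curve can be real only if
all of the chosen nodes are real.

\subsection{The subdivision}

Fix $\delta$ and $\theta$, let $d$ be large, and let $e$ be an even integer nearest
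to $d^{2/3}$. Let $T$ be the set of $(i,j)\in\Z_{\geq0}^2$ with $i+j\leq d$, so that
$|T|=n+\delta+1$. For $\alpha\geq0$ and $\beta\geq1$, set $i_\alpha:=\alpha(e+1)$ and
\[
   I_\alpha:=\{i_\alpha,\dotsc,i_\alpha+e\}\,,\qquad
   J_0:=\{0,\dotsc,\delta\}\,,\qquad
   J_\beta:=\delta+1+I_{\beta-1}\,.
\]
The nonempty sets $(I_\alpha\times J_\beta)\cap T$ with $\alpha,\beta\geq0$ partition
$T$ into {\it tiles}. A tile is a {\it square} in column $\alpha$ if it is all of
$I_\alpha\times J_\beta$ and $\beta\geq1$. Let $0,\dotsc,A-1$ be the columns which
contain a square. In each of them the squares are stacked on the tile
$I_\alpha\times J_0$, which we call its {\it foot}. All remaining tiles are
{\it leftover}. Only $O(de)$ points of $T$ lie outside the squares. Hence the number
$K$ of squares satisfies
\begin{equation}\label{E:K}
   K\mu\ =\ n-O(d^{5/3})\qquad\text{and}\qquad K\nu\ =\ 3d^2+O(d^{5/3})\,.
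\end{equation}

Let $u$ be a convex piecewise linear function on $[0,\infty)$ whose maximal domains
of linearity are the segments spanned by the $I_\alpha$ and the unit segments
between them. Define $v$ in the same way from the $J_\beta$. Our lifting function is
$\omega(i,j):=u(i)+v(j)$. A {\it face} is a nonempty set
$\sigma=(I\times J)\cap T$, where $I$ is a maximal domain of linearity of $u$ or an
endpoint of one, and likewise for $J$ and $v$. Every tile is a face. For each face,
choose an affine function $m\mapsto\zeta_\sigma\cdot m+\kappa_\sigma$ which equals
$\omega$ on $\sigma$ and is smaller on $T-\sigma$. Distinct squares have distinct
slopes $\zeta_\sigma$.

For $c\in\C^T$, $\tau>0$, and $z=(x,y)$, set
\[
   F^\tau_c(z)\ :=\ \sum_{m\in T}c_m\tau^{\omega(m)}z^m\qquad\text{and}\qquad
   F_{c,\sigma}(z)\ :=\ \sum_{m\in\sigma}c_mz^m\,.
\]
Write $\tau^{-\zeta}z$ for $(\tau^{-\zeta_1}x,\tau^{-\zeta_2}y)$. Then, coefficient
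by coefficient,
\begin{equation}\label{E:limit}
   \lim_{\tau\to0}\ \tau^{-\kappa_\sigma}F^\tau_c(\tau^{-\zeta_\sigma}z)\ =\
   F_{c,\sigma}(z)\,.
\end{equation}
To {\it place} a point $z\in(\C^\times)^2$ on a face $\sigma$ is to add the point
$\tau^{-\zeta_\sigma}z$ to a configuration $P_\tau$. By~\eqref{E:limit}, the condition
that $F^\tau_c$ vanish there tends to the linear equation $F_{c,\sigma}(z)=0$.

\subsection{The configuration}

We place three kinds of points.
\smallskip

(a) On each leftover tile $\sigma$, place $|\sigma|$ general real points. Their
equations say that $c$ vanishes on $\sigma$.
\smallskip

(b) Fix distinct nonzero real numbers $y_0,\dotsc,y_\delta$, and write
$g_i(y):=\sum_{j=0}^\delta c_{ij}y^j$. On the foot of column $\alpha$, place $e$
distinct real points $(x_{\alpha k1},y_k),\dotsc,(x_{\alpha ke},y_k)$ for each $k$.
Their equations say that
\[
   \sum_{l=0}^e g_{i_\alpha+l}(y_k)\,x^l\ =\
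   g_{i_\alpha}(y_k)\prod_{l=1}^e\Bigl(1-\frac{x}{x_{\alpha kl}}\Bigr)\,.
\]
They determine all coefficients on the foot from $g_{i_\alpha}$. In particular,
$g_{i_\alpha+e}(y_k)=\gamma_{\alpha k}\,g_{i_\alpha}(y_k)$, where
$\gamma_{\alpha k}:=\prod_lx_{\alpha kl}^{-1}$ may be any nonzero real number. On
each face $\{i_\alpha+e,\,i_{\alpha+1}\}\times J_0$ between two feet, place the
points $(-1,y_0),\dotsc,(-1,y_\delta)$. Their equations say that
$g_{i_{\alpha+1}}=g_{i_\alpha+e}$.
\smallskip

(c) For each square $\sigma$ we will choose an odd number $s_\sigma$. Let $U_\sigma$
and $N_\sigma$ be given by Lemma~\ref{L:pencil} with $s=s_\sigma$, and place the
$\mu$ points of part~(i) on $\sigma$. Their equations say that $F_{c,\sigma}$ is a
fixed monomial times an element of $U_\sigma$. Each of the two lower corners of
$\sigma$ forms a face with the lattice point directly beneath it. Place the point
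$(1,-1)$ on both of these faces. Its equation says that the two coefficients on that
face are equal. By part~(iii), these $\mu+2$ equations determine the $\mu+2$
coefficients on $\sigma$ from those at the upper corners of the tile beneath $\sigma$.
\smallskip

Beginning with $g_0$, each of these steps has as many equations as it has new
coefficients, and it determines them uniquely. Thus we have placed
$|T|-(\delta+1)=n$ points, and their equations are independent. Their solution space
$W_0$ has the coordinates $a_k:=g_0(y_k)$, for $k=0,\dotsc,\delta$.

The number of real points is $(n-K\mu)+\sum_\sigma s_\sigma$. For this to equal $r$
we need $\sum_\sigma s_\sigma=K\mu-(n-r)$. The right side has the parity of $K$. It
lies between $K$ and $K\mu$ for large $d$, by~\eqref{E:K} and because
$r\geq\theta n$. We may therefore choose odd numbers $s_\sigma\in[1,\mu]$ with this
sum, any two of which differ by at most 2. Then
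\begin{equation}\label{E:s}
   s_\sigma\ \leq\ r/K+2\,.
\end{equation}

It remains to choose the numbers $\gamma_{\alpha k}$. A {\it selection} is a set of
$\delta$ pairs $(\sigma_i,z_i)$, where $z_i\in N_{\sigma_i}$ and the squares
$\sigma_i$ lie in columns $\alpha_i\geq1$, any two of which differ by at least 2.

\begin{lemma}\label{L:selection}
For general real numbers $\gamma_{\alpha k}$, each selection extends to a
nondegenerate solution $([c],z_1,\dotsc,z_\delta)$, with $[c]\in\P(W_0)$, of the system
\begin{equation}\label{E:system}
   F_{c,\sigma_i}(z_i)\ =\ \partial_xF_{c,\sigma_i}(z_i)\ =\
   \partial_yF_{c,\sigma_i}(z_i)\ =\ 0\,,\qquad i=1,\dotsc,\delta\,.
\end{equation}
\end{lemma}

\begin{proof}
By (b) and Lagrange interpolation, the coefficients at the upper corners of the foot
of column $\alpha$ are the linear forms $\lambda_\alpha$ and $\lambda_{\alpha+1}$ on
$W_0$, where
\[
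   \lambda_\alpha\ :=\ \sum_{k=0}^\delta
   \frac{\gamma_{0k}\dotsb\gamma_{\alpha-1,k}}{\prod_{l\neq k}(y_k-y_l)}\ a_k\,.
\]
Thus $\lambda_1,\dotsc,\lambda_A$ may be any real linear forms whose coefficients are
all nonzero. Let $\sigma$ be a square in column $\alpha$. By (c) and
Lemma~\ref{L:pencil}(iii), the element of $U_\sigma$ given by $c$ is the image of
$(\lambda_\alpha(c),\lambda_{\alpha+1}(c))$ under an isomorphism $\C^2\to U_\sigma$
which does not depend on the $\gamma_{\alpha k}$.

Fix a selection. As $z_i$ is not a base point, the linear form
$\phi_i(c):=F_{c,\sigma_i}(z_i)$ is a fixed nonzero combination of
$\lambda_{\alpha_i}$ and $\lambda_{\alpha_i+1}$. Let $\psi_i$ be a second fixed
combination, independent of the first. Consider the condition that
$\phi_1,\dotsc,\phi_\delta,\psi_i$ be a basis of $W_0^*$ for each $i$. It is Zariski
open in $\lambda_1,\dotsc,\lambda_A$. It is also nonempty: the indices $\alpha_i$ and
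$\alpha_i+1$ are all distinct, so over $\C$ we may arrange that $\phi_i=a_i$ and
$\psi_i=a_0$. Hence for general real $\gamma_{\alpha k}$ it holds for all of the
finitely many selections.

Let $[c]$ be the common zero of $\phi_1,\dotsc,\phi_\delta$. Since $\psi_i(c)\neq0$,
the polynomial $F_{c,\sigma_i}$ is nonzero. It defines the member of the pencil
$U_{\sigma_i}$ through $z_i$, and this has a node at $z_i$. Thus we have a solution
of~\eqref{E:system}. Its Jacobian matrix is block triangular. The diagonal blocks are
the differential of $(\phi_1,\dotsc,\phi_\delta)$ on $\P(W_0)$ and the Hessians at the
$\delta$ nodes, and all of these are invertible.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
Only the upper bound remains. Choose the $\gamma_{\alpha k}$ as in
Lemma~\ref{L:selection}. Let $W_\tau$ be the space of those $c$ for which $F_c^\tau$
vanishes on $P_\tau$. The $n$ limiting equations are independent. Hence for small
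$\tau$ the points of $P_\tau$ are distinct and impose independent conditions, and
$W_\tau\to W_0$ as $\tau\to0$. In particular, $P_\tau$ is a real configuration of
type $r$.

A nondegenerate solution persists when the equations are perturbed.
By~\eqref{E:limit} and Lemma~\ref{L:selection}, for small $\tau$ each selection gives
a curve through $P_\tau$ with singular points
\[
   \tau^{-\zeta_{\sigma_1}}z'_1\,,\ \dotsc\,,\ \tau^{-\zeta_{\sigma_\delta}}z'_\delta\,,
\]
where $z_i'$ is as close to $z_i$ as we wish. Let $B\subset(\C^\times)^2$ be a compact
set, stable under conjugation, whose interior contains every $N_\sigma$. Fix $\tau$ so
small that, in addition, the sets $\tau^{-\zeta_\sigma}B$ for distinct squares $\sigma$
are disjoint. The solutions persist again when we replace $P_\tau$ by a sufficiently
close general real configuration $P$ of type $r$.

Each resulting curve has $\delta$ distinct singular points. By Lemma~\ref{L:general}
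it is $\delta$-nodal, and so these are all of its singular points. Thus different
selections give different curves. If one of these curves is real, then conjugation
permutes its nodes. It also preserves each set $\tau^{-\zeta_{\sigma_i}}B$, and so it
fixes each node. Then each $z_i'$ is real, and hence so is each $z_i$.

Each column has $O(d^{1/3})$ squares, while $K$ has order $d^{2/3}$. The number of sets
of $\delta$ squares which occur in selections is therefore
$(1+O(d^{-1/3}))K^\delta/\delta!$. Each such set carries $\nu^\delta$ selections. By
Lemma~\ref{L:pencil}(ii) and~\eqref{E:s}, at most $(r/K+O(e^{3/2}))^\delta$ of them have
every $z_i$ real. We have $Ke^{3/2}=O(d^{5/3})$. By~\eqref{E:K}, the number of nonreal
$\delta$-nodal curves through $P$ is thus at least
\[
   \frac{(3d^2)^\delta-r^\delta}{\delta!}\ -\ O\bigl(d^{2\delta-1/3}\bigr)\,.
\]
By Lemma~\ref{L:bezout} with $t=j=0$, there are at most $(3d^2)^\delta/\delta!$ such
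curves in all, real or not. Therefore
$R(P)\leq r^\delta/\delta!+O(d^{2\delta-1/3})$.
\end{proof}

\begin{rem}
The restriction on $\delta$ in Corollary~\ref{C:uniform} comes from the curves with
$(t,j)\neq(0,0)$. We estimate their number by a complex count, which loses a factor of
$6^\delta$. We do not know whether $R_{\min}(d,\delta,n)$ remains asymptotic to
$n^\delta/\delta!$ when $\delta$ is a small power of $d$. We also do not know whether
the hypothesis of Theorem~\ref{T:surface} can be dropped. It is an obstacle to using
our proof on other real surfaces, where a component of a real curve may bound an
orientable subsurface of positive genus.
\end{rem}

\end{document}
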